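\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\be}{\boldsymbol{\eta}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Frac}{Frac}
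\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{T}{Theorem}
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}

\begin{document}

\title{Eisenstein Extensions in the Siegel Tower\\ and the Main Conjecture for Standard $L$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Following Harder's principle that Eisenstein series produce the extensions predicted by $L$-values, we attach extensions of Galois modules to the zeros of the $p$-adic standard $L$-function of an ordinary Siegel cusp form of any degree. This proves the Eisenstein divisibility in the cyclotomic main conjecture, away from $p$ and from the weights in $\frac12\Z_{\ge0}$, up to a class group term which vanishes under Greenberg's conjecture. The new step is to pass from $\Sp_{2n}$ to $\Sp_{2n+2j}$ with $j$ large, where one can show that the Klingen-Eisenstein family does not vanish.

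\emph{Classification:} 11R23, 11F46, 11F33, 11F80
\end{abstract}

\section*{Introduction}

Let $p$ be an odd prime and fix an isomorphism $\overline{\Q}_p\simeq\mathbb{C}$. Let $\cO$ be the ring of integers in a finite extension of $\Q_p$, which we enlarge whenever necessary. Let $f$ be a Siegel cusp form of degree $n\ge1$, scalar weight $k\ge n+1$ and level prime to $p$, generating an irreducible representation $\pi$ of $\Sp_{2n}(\mathbb{A})$. Choose a finite set $\Sigma$ of primes containing $2$, $p$ and the divisors of the level. We write $G_\Sigma$ for the Galois group over $\Q$ of the maximal extension unramified outside $\Sigma$ and $\infty$, $G_p$ for a decomposition group at $p$, and $\varepsilon$ for the cyclotomic character. Let $\rho:G_\Sigma\to\GL(V)$ be the standard Galois representation of $f$, on a free $\cO$-module of rank $2n+1$. We assume throughout:
\begin{itemize}
\item $\rho\otimes\overline{\Q}_p$ is irreducible;
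\item $f$ is ordinary, i.e.\ its Satake parameters at $p$ have the valuations $0,\pm(k-1),\dots,\pm(k-n)$.
\end{itemize}
Then $V$ has a $G_p$-stable saturated submodule $V^+$ of rank $n$, on whose graded pieces inertia acts by $\varepsilon^{k-1},\dots,\varepsilon^{k-n}$.

Let $\chi$ be an even character of $G_\Sigma$ of finite order. Let $\Lambda=\cO[[\Gamma]]$ be the Iwasawa algebra of the cyclotomic $\Z_p$-extension, and let $\be:G_\Sigma\to\Lambda^*$ be $\chi$ times the tautological character. A \emph{point} is a specialisation $\eta:G_\Sigma\to\overline{\Q}_p^*$ of $\be$. Its \emph{weight} is the number $\kappa\in\overline{\Q}_p$ with $\eta=\varepsilon^\kappa$ on an open subgroup. We call $\eta$ \emph{exceptional} if $\kappa\in\frac12\Z_{\ge0}$.

The values $L^\Sigma(-n,\pi\times\eta)$ at the points of weight $k$ are critical. They are interpolated by a $p$-adic $L$-function $L_p\in\Frac\Lambda$, due to B\"ocherer-Schmidt \cite{BS} and Liu \cite{Li} (see Proposition \ref{LP}). On the other side we put $\mathbf{V}=V\otimes\Lambda(\be^{-1}\varepsilon^{n+1})$ and have the dual Selmer group
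$$X=\ker\Big(H^1(G_\Sigma,\mathbf{V}\otimes_\Lambda\Lambda^\vee)\to H^1(G_p,\mathbf{V}/\mathbf{V}^+\otimes_\Lambda\Lambda^\vee)\Big)^\vee ,$$
where $\vee$ denotes the Pontryagin dual. It classifies extensions of $\eta\varepsilon^{-n-1}$ by $\rho$.

In \cite{Ca} Caspar shows that the Eisenstein class of a Hilbert modular surface gives a non-split extension of a Tate module by a Dirichlet character. Its class is a power of a unit, with a zeta value in the denominator of the exponent. This is an instance of Harder's programme \cite{Ha}: the extensions that an $L$-value predicts should come from an Eisenstein series with this value in its constant term. For $\rho$ the $p$-adic form of the prediction is the main conjecture \cite{Gr}, which says $\ord_\eta L_p=\length X_\eta$ apart from trivial zeros. The inequality $\le$ is the half that asks for the construction of extensions. We prove it for all $n$.

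Let $F$ be the real abelian field cut out by $\chi^2$ and the square of the Teichm\"uller character. Let $Y$ be the Galois group of the maximal unramified abelian pro-$p$ extension of its cyclotomic $\Z_p$-extension. For a character $\psi$ let $y(\psi)$ be the dimension of the generalised $\psi$-eigenspace in the finite dimensional space $Y\otimes\overline{\Q}_p$.

\begin{T}\label{A}
For every non-exceptional point $\eta$ we have
$$\ord_\eta L_p\;\le\;\length X_\eta+\sum_{a\ge1}y(\eta^{-2}\varepsilon^{2n+2a}).$$
\end{T}

The sum does not depend on $f$, and Greenberg's conjecture predicts $Y\otimes\overline{\Q}_p=0$. There is no hypothesis on the residual representation or on the ramification of $f$ away from $p$.

\begin{T}\label{B}
Suppose that $Y$ is finite. This holds if $\chi^2$ is unramified outside $p$ and $p$ satisfies Vandiver's conjecture, as all $p<2^{31}$ do. Then $L_p$ divides the characteristic ideal of $X$ in $\Lambda[1/p]$, up to factors supported at exceptional points. In particular this applies to $\rho=\Sym^{2n}(T_pE)\otimes\varepsilon^{-n}$, for every $n$ and every elliptic curve $E/\Q$ without complex multiplication and with good ordinary reduction at $p$.
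\end{T}

For $n=1$ divisibilities of this kind go back to Urban \cite{Ur}, who used Klingen-Eisenstein series of degree two. For $n\ge2$ we know of no earlier result. Klingen families of degree $n+1$ have been constructed by Liu \cite{Li2}. The usual obstacle is to show that such a family does not vanish at a zero of its constant term. For unitary groups this has been achieved in small rank (\cite{SU}, \cite{Hs}, \cite{Wa}), through non-vanishing theorems for auxiliary $L$-values; see \cite{Xu} for the state of the problem. We avoid it by raising the degree. Put
$$\theta_i=\be\,\varepsilon^{-n-i},$$
and let $\cL$ be the Kubota-Leopoldt function of Section \ref{SE}.

\begin{T}\label{C}
Let $\eta$ be non-exceptional. There are an odd $j$ and a family $\bF$ of $p$-adic Siegel eigenforms of degree $n+j$ with the eigenvalues of $\rho\oplus\bigoplus_{i=1}^j(\theta_i\oplus\theta_i^{-1})$, such that $\bF(\eta)\ne0$ and all Fourier coefficients of $\bF$ of rank at most $n$ are divisible at $\eta$ by
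$$L_p\cdot\prod_{1\le a\le j/2}\cL(\be^2\varepsilon^{-2n-2a}).$$
\end{T}

The Fourier coefficients of $\bF$ involve products of about $j$ theta constants, and for large $j$ there are enough of these to force non-vanishing. This was suggested by Rallis' tower property for theta lifts \cite{Ra}. We have no bound for $j$, but we need none. For every $j$ the character $\theta_1$ comes directly after $V^+$ in the ordinary flag. So the extensions of $\theta_1$ by the other constituents are counted by $X$ and by class groups, and the minus parts of these cancel against the factors $\cL$.

We say nothing about the $\mu$-invariant, the exceptional points or the opposite divisibility. The Galois representations of Siegel modular forms that we use rest on Arthur's classification \cite{Ar}.

\section{The Eisenstein Family}

The reciprocity map sends uniformisers to geometric Frobenius elements. We write $\eta_\ell$ for the character of $\Q_\ell^*$ given by a Galois character $\eta$, so that $\varepsilon_p(x)=x|x|_p$. An even character $\eta$ of integral weight $\kappa$ corresponds to the Hecke character $\tilde\eta$ with $\tilde\eta_\infty(x)=x^\kappa$, $\tilde\eta_p(x)=\eta_p(x)x^{-\kappa}$ and $\tilde\eta_\ell=\eta_\ell$ for $\ell\neq p$. Complex $L$-functions of $\eta$ are those of $\tilde\eta$. Put $\Sigma_0=\Sigma-\{p\}$, $\Q_0=\prod_{\ell\in\Sigma_0}\Q_\ell$ and $\Z_0=\prod_{\ell\in\Sigma_0}\Z_\ell$.

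\subsection{$p$-adic Siegel Modular Forms}\label{PS}

Let $Q\subset\Sp_{2g}$ be the Siegel parabolic, with Levi elements $m(\gamma)$ and unipotent elements $u(Z)$, and let $QwQ$ be the big cell. Tame levels are principal levels $M\ge3$ supported on $\Sigma_0$; we raise them when necessary. Let $\cV_g$ be the ring of $p$-adic modular forms of degree $g$, i.e.\ of functions on the Igusa tower (\cite{Hi}, Chapter 8).

A form has Fourier coefficients $a(T;h,\gamma)$ for $T\in\Sym_g(\Q)$, $h\in\Sp_{2g}(\Z_0)$ and $\gamma\in\GL_g(\Q_p)$. For a classical form of scalar weight $\kappa$, this is $(\det\gamma)^\kappa$ times the $T$-th coefficient of its translate by $h\,m(\gamma)$. The coefficient vanishes unless $T\ge0$ and $T[\gamma]=\gamma^tT\gamma$ is $p$-integral. We write $\one$ for the characteristic function of the $p$-integral matrices.

The Igusa tower is irreducible. So a form, and also its reduction modulo any ideal of $\cO$, is determined by one $q$-expansion. Moreover, a $q$-series over $\Lambda$ which specialises to forms at a Zariski dense set of points comes from $\cV_g\hat\otimes\Lambda$. By a \emph{family} we mean an element of $\cV_g\hat\otimes\Lambda$ divided by an element of $\Lambda$ which vanishes at no non-exceptional point.

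Let $g=n+j$. Let $P\subset\GL_g(\Z_p)$ be the upper triangular parabolic with blocks of sizes $n,j$, and $P'\subset P$ the subgroup where both blocks have determinant one. A \emph{weight} is a character of $P/P'$. With $t_i=\diag(p1_i,1_{g-i})$ we have commuting operators $U_1,\dots,U_g$ on $P'$-invariant forms, given by
$$a_{U_iG}(T;h,\gamma)=\one(T[\gamma])\sum_{\gamma'\in P't_iP'/P'}a_G(T;h,\gamma\gamma').$$
The ordinary projector is that of $U_nU_g$. If the $U_i$ are units in a $p$-adically complete ring, Hensel's lemma gives unique units $u_1,\dots,u_g$ with
\begin{equation}\label{HEN}
\begin{aligned}
U_i&=p^{-i(i-1)/2}e_i(u_1,pu_2,\dots,p^{n-1}u_n)&&(i\le n),\\
U_{n+i}&=U_n\,p^{-i(i-1)/2}e_i(u_{n+1},pu_{n+2},\dots,p^{j-1}u_g)&&(i\le j),
\end{aligned}
\end{equation}
where $e_i$ is the elementary symmetric polynomial. On the Jacquet module the $U_i$ are the spherical Hecke operators of $\GL_n\times\GL_j$. Hence a classical eigenform of weight $(k_1,\dots,k_g)$ and parahoric level $P$ has the Satake parameters $1$ and $(p^{i-k_i}u_i)^{\pm1}$ at $p$.

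Since $\rho$ is irreducible, the transfer of $\pi$ to $\GL_{2n+1}$ is cuspidal. By Jacquet and Shalika \cite{JS} its Satake parameters $\beta$ at an unramified prime $\ell$ therefore satisfy
\begin{equation}\label{JS}
\ell^{-1/2}<|\beta|<\ell^{1/2}.
\end{equation}
With the assumption on the valuations this shows that $\pi_p$ is a full principal series. So $f$ has a stabilisation of level $\Gamma_0(p)$ on which $U_1,\dots,U_n$ act by units. Let $\alpha$ be the eigenvalue of $U_n$.

Let $\cS$ be the module of $p$-adic cusp forms of degree $n$ and scalar weight $k$. In each tame level its ordinary part has finite rank. Let $\pr$ be the projector of $\cS[1/p]$ onto the generalised eigenspace of this stabilisation, for $U_1,\dots,U_n$ and the Hecke operators outside $\Sigma$. An \emph{$f$-functional} of level $M$ is a linear form on this eigenspace in level $M$ which is an eigenvector for all these operators. We compose it with $\pr$, and extend it to higher tame level by averaging. Non-zero $f$-functionals exist as soon as $M$ is divisible by the level of $f$.

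\subsection{The Siegel-Eisenstein Family}\label{SE}

For an even character $\mu$ of positive integral weight put
$$\cL(\mu)=L^\Sigma(0,\mu)\big/\gamma_\infty(0,\mu)\gamma_p(0,\mu).$$
By the functional equation this is $L^{\{p\}}(1,\mu^{-1})\prod_{\ell\in\Sigma_0}L_\ell(0,\mu)^{-1}$ times root numbers away from $p$. So $\cL$ is an Iwasawa function, except for a possible simple pole at the trivial character. Outside weight $0$ it has the zeros of the Kubota-Leopoldt function. Put
$$\bb_N=\cL(\be)\prod_{1\le i\le N/2}\cL(\be^2\varepsilon^{-2i}).$$

A \emph{tame section} of degree $N$ is a smooth function $\bs:\Sp_{2N}(\Q_0)\to\Lambda[1/p]$ with $\bs(m(a)u(Z)h)=\be(\det a)\bs(h)$. Call a point $\eta$ of integral weight $\kappa$ \emph{generic} if $\tilde\eta_p$ has conductor $p^r$ with $r\ge2$. For $\kappa>N+1$ let $E(\eta,\bs)$ be the holomorphic Siegel-Eisenstein series of weight $\kappa$ with the following data. The section is $\bs(\eta)$ at $\Sigma_0$ and is spherical outside $\Sigma$. At $p$ it is the $\Gamma_0(p^r)$-eigenvector with support $Q(\Q_p)\Gamma_0(p^r)$ and value $1$ at the identity.

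The next proposition is the ordinary Eisenstein family of Takemori \cite{Ta}, with arbitrary sections at $\Sigma_0$.

\begin{Prop}\label{EIS}
There is a family whose value at every generic point of weight $>N+1$ is $\bb_N(\eta)E(\eta,\bs)$. Its coefficients are $\one(T[\gamma])\,\be_p(\det\gamma)\,A_N(T;h,\bs)$, with $A_N$ as follows.
\begin{enumerate}
\item[(i)] If $T>0$, then $A_N(T;h,\bs)$ equals
$$c_N\,s(T)\,(\be\varepsilon^{-\frac{N+1}2})_p(\det T)\;\cL(\be\chi_T\varepsilon^{-\frac N2})\;W_T(h,\bs)\prod_{\ell\notin\Sigma}F_\ell(T,\be_\ell(\ell)).$$
Here $c_N\in\Lambda^*$, $s(T)$ is a root of unity, $\chi_T$ is the discriminant character, $W_T$ is the Whittaker integral at $\Sigma_0$, and $F_\ell$ is the polynomial part of the Siegel series. For odd $N$ the factor $\cL$ is omitted, and $s(T)=\pm1$ according as $T$ is split over $\Q_p$ or not.
\item[(ii)] If $T=\diag(T',0)$ with $T'$ of size $N'$, then
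$$A_N(T;h,\bs)=(\bb_N/\bb_{N'})\,A_{N'}(T';1,\bs'),$$
where $\bs'$ is the restriction of $\bs(\,\cdot\,h)$ to $\Sp_{2N'}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Part (ii) is the effect of the Siegel operator on a convergent Eisenstein series. For $T>0$ the coefficient is a product of local Whittaker integrals. Those at $\infty$ and outside $\Sigma$ are computed in \cite{Sh}. Those at $\Sigma_0$ are finite sums with coefficients in $\Lambda[1/p]$ and bounded denominators.

At $p$, the intertwining operator sends our section to $p^{-rN(N+1)/2}$ times the big cell section $wu(Z)\mapsto\one(Z)$. Indeed, $\tilde\eta_p^2$ has conductor $p^r$, so no other double coset carries a vector of the same $\Gamma_0(p^r)$-type. The Whittaker integral of the big cell section is $\one(T)$. The local functional equation of the Whittaker integral \cite{Ik} then gives the factor at $p$, including the $\gamma_p$-factors in $\bb_N$ and $\cL$. This proves the formulae at generic points. They lie in $\Lambda$ up to a common denominator, whose zeros have weight in $\{0,\dots,\lfloor N/2\rfloor\}$. Now apply the $q$-expansion principle.
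\end{proof}

\subsection{The Construction of the Klingen Family}\label{KL}

Let $j\ge0$, $g=n+j$ and $N=g+n$. The group $\Sp_{2g}\times\Sp_{2n}$ has an open orbit $\Omega$ on the Lagrangians of $\Sp_{2N}$, consisting of those which meet the second symplectic space trivially. \emph{From now on every tame section is supported on $\Omega(\Q_0)$.} We write symmetric matrices of size $N$ as
$$\bT=\begin{pmatrix}T&R\\R^t&S\end{pmatrix},\qquad R=\begin{pmatrix}R'\\R''\end{pmatrix},$$
with $T$ of size $g$, and with $S$ and $R'$ of size $n$. A point $wu(Z)$ of the big cell lies in $\Omega$ if and only if the off-diagonal block of $Z$ has rank $n$.

For a continuous character $\omega$ of $\Z_p^*$ put $\Phi(R)=\omega(\det R')$ if $R$ is integral and $R'\in\GL_n(\Z_p)$, and $\Phi(R)=0$ otherwise. Put $\Psi(\bT)=\one(T)\one(S)\Phi(R)$. As in \cite{BS} we twist the Eisenstein family by $\Psi$ and restrict it to $\Sp_{2g}\times\Sp_{2n}$. The result $\bK=\bK_g(\bs)$ has the $(T,S)$-th coefficient
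\begin{equation}\label{K}
\sum_R\Psi(\bT[\gamma])\,\be_p(\det\gamma)\,A_N(\bT;h,\bs),\qquad\gamma=\diag(\gamma_1,\gamma_2).
\end{equation}
For $\omega$ of finite order the twist is a finite combination of translations by elements $u(Z)$ at $p$. Hence $\bK$ is a family in the two variables $\eta,\omega$. Its weight is $(\eta_p\omega,\eta_p)$ on the first factor and $\eta_p\omega$ on the second. It is cuspidal on the second factor, because $\bT\ge0$ and $\operatorname{rank}R=n$ force $S>0$.

Now specialise to $\omega(x)=x^k\be_p(x)^{-1}$, let $\lambda$ be an $f$-functional, and put
$$\bF=(1\otimes\lambda)\bK_g(\bs).$$
This is a family of degree $g$ and weight $(k,\be_p)$.

\begin{Lem}\label{EIG}
Outside $\Sigma$ the family $\bF$ has the Hecke eigenvalues of $\rho\oplus\bigoplus_{i\le j}(\theta_i\oplus\theta_i^{-1})$. It is also an eigenform for all $U_i$. In \eqref{HEN} the units $u_1,\dots,u_n$ are those of $f$, and $u_{n+1}=\dots=u_g=\be_p(p)$.
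\end{Lem}

\begin{proof}
Let $\ell\notin\Sigma$. Take $\eta$ generic of large weight and $\omega$ of finite order. Then $\bK$ is the restriction of a convergent Eisenstein series. By our condition on $\bs$ only rational Lagrangians in $\Omega$ contribute to it. The sections on $\Omega(\Q_\ell)$ form the representation induced, without normalisation, from the representation $(\eta_\ell\circ\det)\boxtimes C^\infty(\Sp_{2n}(\Q_\ell))$ of $\GL_j\times\Sp_{2n}$. Left and right convolution agree on spherical functions on $\Sp_{2n}(\Q_\ell)$. So a Hecke operator on the first factor acts on $\bK$ as the operator on the second factor obtained by specialising $j$ Satake parameters to $\theta_{i,\ell}(\ell)$. By density this holds for all $(\eta,\omega)$. Now apply $\lambda$.

At $p$ we compute with $\Phi$. Let $i\le n$ and $C=\GL_n(\Z_p)$. Then
$$\sum_{\gamma_1\in P't_iP'/P'}\Phi(\gamma_1^tR)=\sum_{\gamma_2\in\SL_n(\Z_p)t_i\SL_n(\Z_p)/\SL_n(\Z_p)}\Phi(R\gamma_2).$$
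Indeed, both sides vanish unless $R'\in Ct_i^{-1}C$ and $R''R'^{-1}$ is integral. In that case each side has exactly one non-zero term, namely $\omega(p^i\det R')$. So $U_i$ acts on $\bK$ in the same way on both factors.

Now take $t_{n+i}$ and fix the coset of the lower block of $\gamma_1$. The sum over the upper right block gives $\Phi(pR)$. So $U_{n+i}$ on the first factor acts as $\be_p(p)^i\,p^{-i(i-1)/2}e_i(1,p,\dots,p^{j-1})\,U_n$ on the second. Compare with \eqref{HEN}.
\end{proof}

\subsection{The Constant Terms and the $p$-adic $L$-Function}

We say that a function on the generic points of weight $k$ is \emph{elementary} if it has the form $c_0c^r\zeta$. Here $p^r$ is the conductor at $p$, $c_0$ and $c$ are non-zero constants, and $\zeta$ is a root of unity depending on the point. Gauss sums modulo $p^r$ are elementary, since $r\ge2$.

\begin{Prop}\label{LP}
There is an element $L_p\in\Frac\Lambda$, regular at the non-exceptional points, whose value at the generic points of weight $k$ is $L^\Sigma(-n,\pi\times\eta)$ times an elementary function. For $j=0$ and all $\bs$ and $\lambda$, the family $\bF$ lies in $L_p\cdot(\cV_n\hat\otimes\Lambda)[1/p]$.
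\end{Prop}

\begin{proof}
Here $\Omega\simeq\Sp_{2n}$, so $\bs$ is an element of $C_c^\infty(\Sp_{2n}(\Q_0))\otimes\Lambda$. Let $\eta$ be generic of weight $k$. Applying $U_n^r$ to the second factor of $\bK$ replaces $\Psi$ by $\eta_p(p)^{nr}\one(T)\one(S)\Phi(p^rR)$. On the support of this function $\bT$ is non-singular and split over $\Q_p$, and $\det\bT\in(-1)^n(\det R)^2(1+p^r\Z_p)$.

By Proposition \ref{EIS}(i), $U_n^r\bK(\eta)$ is then $\bb_{2n}(\eta)$ times the restriction of an Eisenstein series with a big cell section at $p$. The Fourier transform of this section is an elementary multiple of
$$\one(T)\one(S)\,\tilde\eta_p(\det R)\,1_{p^{-r}\GL_n(\Z_p)}(R).$$
For $k\le2n+1$ the Eisenstein series is defined by analytic continuation. This causes no change: only non-singular coefficients occur, and for $k\ge n+1$ these vanish unless $\bT>0$ and are then given by the same formula \cite{Sh}.

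Fourier inversion gives a Gauss sum. The section is supported on those $wu(Z)$ for which $Z$ is integral with off-diagonal block in $\GL_n(\Z_p)$. The group $Q(\Z_p)\times Q(\Z_p)$ of $\Sp_{2n}\times\Sp_{2n}$ fixes the section and acts transitively on its support. As a function on $\Omega(\Q_p)=\Sp_{2n}(\Q_p)$, the section is therefore an elementary multiple of the characteristic function of $\Gamma_0(p)w\Gamma_0(p)$. This last function does not depend on $\eta$.

By \eqref{JS}, the classical forms of weight $k$ in the generalised eigenspace of $f$ are cuspidal. On the classical forms in the image of $\pr$ the operator $U_n$ acts by $\alpha$, since the Satake parameter at $p$ is regular. The doubling formula \cite{GPR} now gives
$$(1\otimes\pr)\bK(\eta)=e(\eta)\,L^\Sigma(-n,\pi\times\eta)\cdot\mathbf{k}(\bs(\eta)).$$
The function $e$ is elementary and independent of $\bs$. It includes the archimedean integral, which is non-zero for $k>n$. The tensor $\mathbf{k}(\bs(\eta))$ arises from the reproducing kernel of the cusp forms of level $\Gamma_0(p)$ by applying $\bs(\eta)$, the Hecke operator $[\Gamma_0(p)w\Gamma_0(p)]$, and $\pr$. It is linear in $\bs(\eta)$ and has no other dependence on $\eta$.

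The Hecke operator is invertible, since it comes from the longest element of the finite Hecke algebra, which is central and invertible. So $\mathbf{k}(\bs)\neq0$ if $\bs$ is the characteristic function of a small level group. This choice defines $L_p$. For general $\bs$ we obtain $\bF=L_p\cdot(1\otimes\lambda)\mathbf{k}(\bs)$.
\end{proof}

\begin{Rmk}
The interpolated values lie at $k-n\ge1$ and are non-zero, so $L_p\ne0$. The proposition determines $L_p$ up to $\Lambda[1/p]^*$. To see this, let $H\in\Frac\Lambda$ have elementary values, let $\xi$ be a character of $\Gamma$ of finite order, and put $H_\xi(\eta)=H(\eta\xi)/H(\eta)$. For large conductor the values of $H_\xi$ are roots of unity. Take a point of weight $k$ as origin of the character group. Galois conjugation gives $H_\xi\circ[v]=H_\xi^v$ for a suitable integer $v>1$ prime to $p$, so $H_\xi$ has no zeros or poles. The finite divisor of $H$ is thus invariant under all $\xi$, and hence is zero. In particular $L_p$ agrees with the functions of \cite{BS} and \cite{Li} up to a unit and Euler factors at $\Sigma_0$.
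\end{Rmk}

\begin{Cor}\label{CT}
For every $j$, the coefficients of $\bF$ of rank at most $n$ are divisible by $L_p\cdot\bb_{2n+j}/\bb_{2n}$ at every non-exceptional point.
\end{Cor}

\begin{proof}
Using $\SL_g(\Z)$ we may assume $T=\diag(T',0)$ with $T'$ of size $n$, where $h$ and $\gamma_1\in\GL_g(\Z_p)$ are arbitrary. Then $R''=0$ in \eqref{K}, because $\bT\ge0$. Let $a$ be the upper left block of $\gamma_1$. The value $\Phi(\gamma_1^tR)$ is $\omega(\det a)\Phi(R')$ if $a\in\GL_n(\Z_p)$, and zero otherwise. By Proposition \ref{EIS}(ii), our coefficient is a multiple of $\bb_{2n+j}/\bb_{2n}$ times a coefficient of $(1\otimes\lambda)\bK_n(\bs')$. The restricted section $\bs'$ is again supported on the open orbit, so Proposition \ref{LP} applies.
\end{proof}

\section{Non-Vanishing High in the Tower}

In this section we prove Theorem \ref{C}. We first show that an $f$-functional cannot vanish on all multiples of a non-zero form. The argument is the one by which regular rings are shown to be strongly $F$-regular \cite{HH}.

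\begin{Lem}\label{FR}
Let $\lambda\ne0$ be an $f$-functional of level $M$, and let $H\in\cS$ be a non-zero form of level $M$. Then $\lambda(HG)\ne0$ for some $p$-adic form $G$ of scalar weight $0$ and level $M$.
\end{Lem}

\begin{proof}
We work in level $M$. Let $B$ be the ring of forms of weight $0$. It is the ring of functions on the ordinary locus of the minimal compactification, which is affine. Put
$$I=\{H'\in\cS:\lambda(H'B)=0\}.$$
This is a closed and saturated $B$-submodule of $\cS$.

Let $U=U_n$, and let $\phi$ be translation by $m(p^{-1})$. Up to a tame twist, $\phi$ is the square of the canonical lift of Frobenius. We have $U\phi=1$ and $U(H'\cdot\phi G)=U(H')G$. Since $\lambda U=\alpha\lambda$, it follows that $UI\subset I$.

Assume $I\ne0$, and let bars denote reduction modulo the maximal ideal of $\cO$. Then $\bar I\ne0$. Let $x$ be a geometric closed point of the ordinary locus outside the boundary. By Serre-Tate theory \cite{Ka}, the completed local ring at $x$ is the algebra of $\overline{\mathbb{F}}_p$-valued measures on $\Sym_n(\Z_p)$. The operator $U^\nu$ maps it to the completed local ring at $\phi^\nu(x)$, by restricting a measure to $p^{2\nu}\Sym_n(\Z_p)$ and rescaling.

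The ordinary locus is irreducible, so the completion of $\bar I$ at $x$ contains a measure $\mu\ne0$. For every large $\nu$, some coset $S_0+p^{2\nu}\Sym_n(\Z_p)$ has non-zero mass. Multiply $\mu$ by the Dirac measure at $-S_0$ and apply $U^\nu$. The result has non-zero total mass, so it is a unit. Hence $\bar I=\bar\cS$ at $\phi^\nu(x)$. The point $x$ is periodic under $\phi$, so $\bar I=\bar\cS$ at $x$.

Thus $\bar\cS/\bar I$ is killed by a power of the ideal of the boundary. For $H'\in\bar\cS$, the form $\phi^\nu H'$ is the $p^{2\nu}$-th power of a cusp form, and so it lies in $\bar I$ for large $\nu$. Then $H'=U^\nu\phi^\nu H'\in\bar I$. We get $\bar I=\bar\cS$, hence $I=\cS$ and $\lambda=0$. This contradiction shows $I=0$.
\end{proof}

\begin{Thm}\label{NV}
Let $\eta$ be non-exceptional. There are an odd $j$, a tame section $\bs$ and an $f$-functional $\lambda$ with $\bF(\eta)\ne0$.
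\end{Thm}

\begin{proof}
We keep $\omega(x)=x^k\eta_p(x)^{-1}$ fixed. We use sections supported on the big cell, with $\bs(wu(Z))=\varphi(Z)$ for a Schwartz function $\varphi$. For these $W_\bT(1,\bs)=\hat\varphi(\bT)$, and the singular coefficients at $h=1$ vanish by Proposition \ref{EIS}(ii).

\emph{Step 1: a non-zero form from $j=1$.} Let $g=n+1$ and take
$$\hat\varphi(\bT)=\varphi_0(T)\varphi_1(R)\varphi_0(S),$$
where $\varphi_0$ denotes the characteristic function of the $\Z_0$-integral matrices. For $\varphi_1$ take the characteristic function of a small neighbourhood of $R_0=\binom{1_n}{0}$, multiplied by the additive character given by a large multiple of $R_0$. Then the Fourier transform of $\varphi_1$ is supported on matrices of rank $n$ at each $\ell\in\Sigma_0$. So the section is supported on $\Omega(\Q_0)$.

For $d\ge0$ divisible by $p-1$, the point $\eta\varepsilon^{-d}$ is again non-exceptional. Let $H_d$ be the coefficient at $T=2\cdot1_{n+1}$, on the first factor, of $\bK_{n+1}(\eta\varepsilon^{-d},\omega)$. It is a $p$-adic cusp form of degree $n$ and weight $k-d$. It depends continuously on $d$, and its tame level does not depend on $d$.

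In the coefficient of $H_d$ at $S=1_n$ only $R=R_0$ contributes, if the neighbourhood is small enough. For this term $\det\bT=2$, so all $F_\ell$ equal $1$. Since $N=2n+1$ is odd, there is no factor $\cL$. Hence $H_d\ne0$. Fix an even $M$ divisible by the levels of $f$ and of the $H_d$, and an $f$-functional $\lambda\ne0$ of level $M$.

\emph{Step 2: multiplication by theta constants.} Let $\varphi_2$ be a Schwartz function on the $2d\times n$ matrices over $\Q_0$, and put
$$\vartheta=\sum_{R_2}\varphi_2(R_2)\,q^{R_2^tR_2/2},$$
where $R_2$ runs over the rational matrices integral outside $\Sigma_0$. Every homogeneous polynomial of degree $2d$ in theta constants with characteristics in $M^{-1}\Z^{2n}$ has this form. Let $g=n+1+2d$, divide $R$ into blocks $R_1,R_2$ with $n+1$ and $2d$ rows, and take
$$\hat\varphi(\bT)=\varphi_0(T)\,\varphi_1(R_1)\,\varphi_2(R_2)\,\varphi_0(S-\tfrac12R_2^tR_2).$$
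Because of the factor $\varphi_1$ this section is supported on $\Omega(\Q_0)$.

Let $T=2\cdot1_g$, and let $\bT'$ be the matrix of size $2n+1$ with blocks $2\cdot1_{n+1}$, $R_1$ and $S-\frac12R_2^tR_2$. At an odd prime $\ell$, the matrix $\bT$ is integral if and only if $R_2$ and $\bT'$ are. In that case $\bT$ is equivalent over $\Z_\ell$ to the sum of $\bT'$ and $d$ hyperbolic planes, as $d$ is even. So $s(\bT)=s(\bT')$, and the reduction formula for local densities \cite{Ki} gives $F_\ell(\bT,x)=F_\ell(\bT',\ell^dx)$. Also $\det\bT=4^d\det\bT'$. By Proposition \ref{EIS}(i), the $T$-th coefficient of $\bK_g(\eta,\omega)$ is therefore a non-zero constant times $\vartheta H_d$. So the $T$-th coefficient of $\bF(\eta)$ is a non-zero constant times $\lambda(\vartheta H_d)$.

\emph{Step 3: the choice of $\vartheta$.} Let $\Theta$ be the ring generated by the products of two theta constants with characteristics in $M^{-1}\Z^{2n}$. By Igusa's fundamental lemma \cite{Ig}, its normalisation is the graded ring of modular forms for $\Gamma(M^2,2M^2)$. So there is a modular form $c\ne0$ in the conductor: $cG\in\Theta$ for every modular form $G$ for this group. Replacing $c$ by a power of its norm, we may assume that it has level $M$ and weight $d_0$ divisible by $p-1$.

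By Lemma \ref{FR} there is a $p$-adic form $G$ of weight $0$ with $\lambda(cH_{d_0}G)\neq0$. The Hodge bundle is ample on the minimal compactification, and the ordinary locus is the complement of the Hasse divisor. So $G$ is a limit of classical forms $G_\nu$ of level $M$ whose weights $d_\nu$ are divisible by $(p-1)p^\nu$. The forms $cG_\nu H_{d_0+d_\nu}$ have weight $k$ and converge to $cGH_{d_0}$. Hence $\lambda(cG_\nu H_{d_0+d_\nu})\ne0$ for large $\nu$. Take $\vartheta=cG_\nu$, $d=d_0+d_\nu$ and $j=2d+1$.
\end{proof}

Together with Lemma \ref{EIG} and Corollary \ref{CT}, this proves Theorem \ref{C}.

\section{The Galois Realisation}

Fix a non-exceptional point $\eta$ with values in $\cO$, let $\fp\subset\Lambda$ be its kernel, and take $j$ and $\bF$ from Theorem \ref{NV}. Put
\begin{equation}\label{M}
e=\ord_\fp L_p+\sum_{1\le a\le j/2}\ord_\fp\cL(\be^2\varepsilon^{-2n-2a}),\qquad D=\Lambda_\fp/\fp^e .
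\end{equation}
We may assume $e>0$.

\subsection{The Hecke Algebra}

Fix a tame level for $\bF$. Consider the $P'$-invariant forms of degree $g=n+j$ whose coefficients of rank at most $n$ all vanish. These are the forms vanishing on the boundary strata of degree at most $n$; they need not be cuspidal.

We use the non-cuspidal Hida theory of Liu and Rosso (\cite{LR}, Theorem 1.3.1, for the partition $(n,j)$ and $r=j-1$). It states the following. The Pontryagin dual of the ordinary part of these forms with coefficients in $\cO[1/p]/\cO$ is finite and free over $\cO[[(1+p\Z_p)^2]]$. Its linear dual $\cM$ is the module of ordinary families. Its specialisations at the algebraic weights $(k_1,k_2)$ with $k_1\gg k_2\gg0$ consist of classical forms. We call these weights \emph{classical}; they are Zariski dense.

The $U_i$ and the Hecke operators outside $\Sigma$ preserve the rank of Fourier coefficients, so they act on $\cM$. Together with the weight algebra they generate a finite algebra over the latter.

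Clear the denominator of $\bF$ and reduce modulo $\fp^e$. By Corollary \ref{CT} and the freeness just quoted, we get an eigenvector in $\cM\otimes D$. It is non-zero modulo $\fp$. So its eigenvalues define a homomorphism from the Hecke algebra to $D$, which is surjective already on the weight algebra after inverting $p$. Let $\TT$ be the local factor through which it passes. By Lemma \ref{EIG} all $U_i$ are units in $\TT$, so \eqref{HEN} defines $u_1,\dots,u_g\in\TT^*$.

Define characters $\Theta_1,\dots,\Theta_{2g+1}:G_p\to\TT^*$ as follows. For $i\le g$ let $\Theta_i(p)=u_i$, and let $\Theta_i$ on $\Z_p^*$ be $x^{-i}$ times the weight of the block containing $i$. Put $\Theta_{g+1}=1$ and $\Theta_{2g+2-i}=\Theta_i^{-1}$. In $D$ the characters $\Theta_1,\dots,\Theta_n$ become those of $V^+$, and $\Theta_{n+i}$ becomes $\theta_i$.

Recall that a cusp eigenform of degree $g'$ and weight $(k_1,\dots,k_{g'})$ with $k_{g'}>g'$ has a semisimple Galois representation of dimension $2g'+1$. At unramified primes different from $p$ its Frobenius eigenvalues are the Satake parameters. If the form is unramified at $p$, the representation is crystalline, with Hodge-Tate weights $0,\pm(k_i-i)$ and with the Satake parameters as Frobenius eigenvalues (see \cite{KS}, \S2).

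\begin{Prop}\label{GAL}
The ring $\TT$ is reduced. Let $z$ be a point of $\TT$ of classical weight $(k_1,k_2)$, with $k_1>k_2>2g+1$. Then $z$ has a semisimple Galois representation $\rho_z$ of dimension $2g+1$ such that
\begin{enumerate}
\item[(i)] $\rho_z|_{G_p}$ is upper triangular with diagonal $\Theta_1,\dots,\Theta_{2g+1}$;
\item[(ii)] $\rho_z$ contains no character of $G_\Sigma$ of weight $k_2-n-1$.
\end{enumerate}
\end{Prop}

\begin{proof}
Filter the classical forms by their vanishing along the boundary strata. By the Siegel operators, the graded pieces embed into direct sums of representations induced from $(\mu\circ\det)\boxtimes\sigma$. Here $\sigma$ is a holomorphic cuspidal representation of degree $n+i$ and $\mu$ is a character of weight $k_2$. Our vanishing condition says $1\le i\le j$.

At $\ell\notin\Sigma$ such a representation has Satake parameters of absolute values $\ell^{\pm(k_2-n-b)}$ for $i<b\le j$. Its other parameters lie between $\ell^{-g}$ and $\ell^{g}$ in absolute value, because $\sigma$ is unitary. So different graded pieces have no common eigensystem. Since $i\ge1$, no parameter has absolute value $\ell^{\pm(k_2-n-1)}$.

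At $p$, the Satake parameters of $z$ have distinct valuations by Section \ref{PS}. So they define a regular character of the torus, and each induced representation contributes at most a line at $p$ to the generalised eigenspace of $z$. Thus $\TT$ acts semisimply in these weights. As $\cM$ is free, $\TT$ is reduced.

The valuations also show that only roots of $\GL_n\times\GL_j$ can take the value $p^{\pm1}$. By Rodier's description of regular principal series \cite{Ro}, the constituent containing our eigenvector is then induced from a spherical representation of $\GL_n\times\GL_j$. So it is spherical, and $\sigma_p$ and $\tilde\mu_p$ are unramified.

Let $\rho_z$ be the sum of the representation of $\sigma$ and the characters $(\mu\varepsilon^{-n-b})^{\pm1}$ for $i<b\le j$. It is crystalline, and its slopes equal its Hodge-Tate weights. This gives (i). A character as in (ii) would be $\varepsilon^{k_2-n-1}$ times a character of finite order, which the absolute values above exclude.
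\end{proof}

The traces of the $\rho_z$ glue to a continuous pseudocharacter $\tau:G_\Sigma\to\TT$. Its image in $D$ is the trace of $\rho\oplus\bigoplus_i(\theta_i\oplus\theta_i^{-1})$.

\subsection{The Extension Classes}

Let $\mathcal{R}$ be the completed local ring of $\TT$ at the preimage of $\fp$. It is reduced and surjects onto $D$. The algebra $\TT[G_\Sigma]/\ker\tau$ is finite over $\TT$. Let $\cA$ be its base change to $\mathcal{R}$.

The characters $\Theta_a$ are distinct modulo $\fp$. Indeed, $\theta_i$ has weight $\kappa-n-i$. As $\eta$ is not exceptional, the $\theta_i^{\pm1}$ have distinct non-zero weights. If $\theta_i$ agreed on $G_p$ with some $\Theta_a^{\pm1}$, $a\le n$, then $\kappa$ would be an integer and $\pi_p$ would have a Satake parameter of absolute value $p^{k-a}$. This contradicts \eqref{JS}.

Choose $g_0\in\cO[G_p]$ on which the $\Theta_a$ take distinct values modulo $\fp$. Let $\epsilon_a\in\cA$ be the projector onto the eigenvalue $\Theta_a(g_0)$, written as a polynomial in $g_0$. By Proposition \ref{GAL}(i) and the density of the classical points,
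\begin{equation}\label{LOC}
\epsilon_b\,\sigma\,\epsilon_a=0\qquad(b>a,\ \sigma\in G_p).
\end{equation}

We number the constituents of $\tau$ over $D$ as $\rho_0=\rho$, $\rho_1=\theta_1$, and $\rho_2,\dots,\rho_{2j}$ for the remaining characters. Modulo $\fp$ they are absolutely irreducible and distinct. Sums of the $\epsilon_a$ lift their central idempotents, and $\epsilon_{n+1}$ belongs to $\rho_1$.

We use Theorem 1.4.4, Proposition 1.5.1 and Theorem 1.5.5 of Bella\"iche-Chenevier \cite{BC}. They say that $\cA$ is a generalised matrix algebra for these idempotents. Its off-diagonal entries lie in finite $\mathcal{R}$-submodules $A_{st}$ of the total ring of fractions of $\mathcal{R}$, with $A_{st}A_{tv}\subset A_{sv}$ and $A_{ss}=\mathcal{R}$. For $s\ne t$ the ideal $A_{st}A_{ts}$ maps to zero in $D$. Finally, put
$$N_s=A_{s1}\Big/\sum_{t\ne s,1}A_{st}A_{t1}\qquad(s\ne1).$$
Then composition with the $(s,1)$-block gives an injection
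\begin{equation}\label{INJ}
\Hom_{\mathcal{R}}(N_s,D)\hookrightarrow H^1(G_\Sigma,\rho_s\theta_1^{-1}\otimes D).
\end{equation}
The cocycles are continuous, because $\TT[G_\Sigma]/\ker\tau$ is finite over $\TT$. By \eqref{LOC} with $a=n+1$, they vanish on $G_p$ for $s\ge2$, and they send $G_p$ into $V^+\otimes D$ for $s=0$.

\begin{Prop}\label{DET}
We have $\sum_{s\ne1}\length\Hom_{\mathcal{R}}(N_s,D)\ge e$.
\end{Prop}

\begin{proof}
First we show that at each minimal prime of $\mathcal{R}$ some $A_{s1}$ with $s\ne1$ is non-zero. Otherwise $(1-\epsilon_{n+1})\cA\,\epsilon_{n+1}$ vanishes at the generic point of a component of $\TT$. Take a point $z$ of this component as in Proposition \ref{GAL}, at which the $\Theta_a(g_0)$ are distinct. Then the line $\epsilon_{n+1}\rho_z$ is stable under $G_\Sigma$. The group $G_p$ acts on it by $\Theta_{n+1}$, so it is a character of weight $k_2-n-1$. This contradicts Proposition \ref{GAL}(ii).

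Now we argue with a determinant, in the manner of \cite{DK}. Let $x_s$ be a column of generators of $A_{s1}$. The Fitting ideal of $N_s$ is generated by the determinants of square matrices $C_s$ over $\mathcal{R}$ for which
$$C_sx_s=\sum_{t\ne s,1}C_{st}x_t,$$
with matrices $C_{st}$ having entries in $A_{st}$. Choose such a system for each $s\neq1$. Let $C$ be the matrix with diagonal blocks $C_s$ and off-diagonal blocks $-C_{st}$. It kills the vector $(x_s)_s$, which is non-zero at every minimal prime. Since $\mathcal{R}$ is reduced, $\det C=0$.

Expand $\det C$. A term whose permutation does not preserve the blocks has a cycle passing through two of them, so it lies in some $A_{st}A_{ts}$. Therefore $\prod_s\det C_s$ maps to zero in $D$. This says $\prod_s\Fitt_D(N_s\otimes D)=0$, i.e.\ $\sum_s\length(N_s\otimes D)\ge e$. As $D$ is self-injective, $\Hom_{\mathcal{R}}(N_s,D)$ has the same length as $N_s\otimes D$.
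\end{proof}

\section{The Main Conjecture}

It remains to bound each term in Proposition \ref{DET} by means of \eqref{INJ}.

\begin{proof}[Proof of Theorem \ref{A}]
For $s=0$ the classes are trivial in $H^1(G_p,\mathbf{V}/\mathbf{V}^+\otimes D)$. The complex
$$\operatorname{Cone}\big(R\Gamma(G_\Sigma,\mathbf{V})\to R\Gamma(G_p,\mathbf{V}/\mathbf{V}^+)\big)[-1]$$
is perfect and commutes with base change. Both groups $H^0$ vanish modulo $\fp$, since $\rho$ is irreducible and the $\Theta_a$ are distinct. Hence the group of all such classes is $\Hom_\Lambda(X,D)$. Its length is at most $\length X_\fp$.

For $s\ge2$ put $\psi=\rho_s\theta_1^{-1}$. This is $\varepsilon^{1-i}$ with $2\le i\le j$, or $\be^{-2}\varepsilon^{2n+1+i}$ with $1\le i\le j$. At $\fp$ its weight is neither $0$ nor $1$. So its local cohomology vanishes at the primes of $\Sigma_0$, and our classes are locally trivial at all of $\Sigma$. Restriction embeds them into the $\psi$-equivariant homomorphisms to $D$ from the unramified Iwasawa module of an abelian field. There are three cases.
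\begin{itemize}
\item If $\psi=\varepsilon^{1-i}$, the classes vanish. This follows from Poitou-Tate duality and Soul\'e's theorem \cite{So} that $H^2(G_\Sigma,\Q_p(i))=0$ for $i\ge2$.
\item If $\psi=\be^{-2}\varepsilon^{2n+1+i}$ with $i=2a$, then $\psi$ is odd. By the theorem of Mazur and Wiles \cite{MW}, its multiplicity in the Iwasawa module is $\ord_\fp\cL(\be^2\varepsilon^{-2n-2a})$. This bounds the length.
\item If $\psi=\be^{-2}\varepsilon^{2n+1+i}$ with $i=2a-1$, then $\psi$ is even, and the length is at most $y(\eta^{-2}\varepsilon^{2n+2a})$.
\end{itemize}
Proposition \ref{DET} now gives
$$e\le\length X_\fp+\sum_{1\le a\le j/2}\ord_\fp\cL(\be^2\varepsilon^{-2n-2a})+\sum_{a\ge1}y(\eta^{-2}\varepsilon^{2n+2a}).$$
By \eqref{M} the first sum cancels.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If $Y$ is finite, all $y(\psi)$ vanish, and the divisibility is Theorem \ref{A}. If $\chi^2$ is unramified outside $p$, then $F\subset\Q(\mu_{p^\infty})^+$. In this case $Y=0$ when $p$ does not divide the class number of $\Q(\mu_p)^+$, which has been verified for $p<2^{31}$ in \cite{HHO}.

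For an elliptic curve as in the theorem, $\rho$ is irreducible by Serre's open image theorem. By Newton and Thorne \cite{NT} it comes from a cuspidal self-dual representation of $\GL_{2n+1}$ with trivial central character. This parameter is simple. So Arthur's multiplicity formula \cite{Ar} gives a holomorphic cusp form $f$ of degree $n$ and weight $n+1$ with this parameter, unramified wherever $E$ has good reduction. It is ordinary because $E$ is.
\end{proof}

\begin{Rmk}
Dropping the local condition at a prime $\ell\ne p$ multiplies the characteristic ideal of the Selmer group by a divisor of the Euler factor of $\rho$ at $\ell$ (\cite{GV}, \S2). So Theorems \ref{A} and \ref{B} imply the same statements for the primitive Selmer group and for the $p$-adic $L$-function completed by these Euler factors.
\end{Rmk}

\end{document}
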